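\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hs}[1]{\overline{|#1|}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{propo}[lemma]{Proposition}

\begin{document}

\title{The sharp constant in the Schinzel-Zassenhaus conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\theta=1.3247\ldots$ be the real root of $X^3-X-1$. We prove that a non-zero algebraic integer of degree $n$ which is not a root of unity has a conjugate of modulus at least $\theta^{3/(2n)}$. The bound is attained in every degree divisible by $3$. This raises Dimitrov's constant $\frac14\log 2=0.1732\ldots$ to the best possible value $\frac32\log\theta=0.4217\ldots$, as conjectured by Boyd. For reciprocal algebraic integers we obtain the larger constant $0.4456\ldots$.
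\end{abstract}

\maketitle

\section{Introduction and main results}

In this paper we determine the optimal constant in the problem of Schinzel and Zassenhaus~\cite{sz}. Write $\hs{\alpha}$ for the \emph{house} of an algebraic integer $\alpha$, the largest modulus of its conjugates. Dimitrov~\cite{dimitrov} proved that $\hs{\alpha}\geq 2^{1/(4n)}$ when $\alpha\neq0$ has degree $n$ and is not a root of unity. Boyd~\cite{boyd} had conjectured the best value of the constant in 1985; see also~\cite{survey,stankov}. We prove that conjecture. Throughout, $\theta$ is the real root of $X^3-X-1$ and
$$
c:=\tfrac32\log\theta=0.42179936\ldots.
$$

\begin{thm}\label{main}
Let $\alpha\neq0$ be an algebraic integer of degree $n$ which is not a root of unity. Then
$$
\hs{\alpha}\geq\theta^{\frac{3}{2n}}=e^{c/n}.
$$
If $3\mid n$, equality holds for the roots of $X^n+X^{2n/3}-1$.
\end{thm}

The last clause follows from the first. The largest roots of $X^3+X^2-1$ have modulus $\theta^{1/2}$, so those of $X^n+X^{2n/3}-1$ have modulus $\theta^{3/(2n)}$, and the inequality then forces their degree to be $n$.

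Call $\alpha$ \emph{reciprocal} if it is conjugate to $1/\alpha$. Such numbers satisfy a stronger bound.

\begin{thm}\label{recip}
If $\alpha$ in Theorem~\ref{main} is reciprocal, then
$$
\hs{\alpha}^{\,n}\geq\frac{\sqrt{17}-1}{2}=1.5615\ldots>e^c=1.5247\ldots.
$$
\end{thm}

We use the following published results.
\begin{itemize}
\item[(A)] (Dimitrov~\cite[Proposition 2.2]{dimitrov}.) If $\alpha_1,\ldots,\alpha_n$ are the roots of a monic integer polynomial, then $\prod_i\big((1-\alpha_i^2/X)(1-\alpha_i^4/X)\big)^{1/2}\in\Z[[1/X]]$.
\item[(B)] (P\'olya; see~\cite[Section 4]{dimitrov}.) A series in $\Z[[1/X]]$ is rational if it continues analytically to the connected complement of a compact set $\cK$ of transfinite diameter $d(\cK)<1$.
\item[(C)] (Smyth~\cite{smyth}.) The conjugates of a non-zero non-reciprocal algebraic integer satisfy $\prod_i\max(1,|\alpha_i|)\geq\theta$.
\item[(D)] (Rhin and Wu~\cite{rhinwu}.) Theorem~\ref{main} holds for $n\leq28$. This comes from their computation of the least house in each of these degrees. The values are compared with $\theta^{3/(2n)}$ in~\cite[Table 2]{stankov}.
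\end{itemize}

Theorem~\ref{recip} is proved in Section~\ref{s:recip} by Dimitrov's method. The new ingredient there is a capacity bound that takes into account the different lengths of the spikes of his hedgehog.

The non-reciprocal case needs a different argument, which runs as follows. Let $P$ be the minimal polynomial of $\alpha$ and $P^\star(z)=z^nP(1/z)$. As in Smyth's work~\cite{smyth}, consider the degree $k$ of the first non-constant term in the expansion of $P/P^\star$. At least $k$ conjugates lie inside the unit circle, so (C) settles the range $n\leq3k$. Suppose that $n>3k$ and the house is too small. Schur's coefficient inequality then bounds the trace of $\alpha^k$ away from zero, and this bound can be nearly attained only if about $k$ conjugates of $\alpha^k$ cluster at one point. A large trace and a cluster both lower the discriminant of $\alpha^k$. We show that the two effects together are incompatible with $[\Z[\alpha]:\Z[\alpha^k]]\geq1$. The error terms are controlled by the resultant of $P$ and $P^\star$, whose use in this subject goes back to Breusch~\cite{breusch} and Cassels~\cite{cassels}.

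Earlier bounds are compared with ours in Section~\ref{s:further}.

\section{The reciprocal case: hedgehogs with spikes of three lengths}\label{s:recip}

We start with a standard reduction, needed for both theorems. Call $\alpha$ \emph{degenerate} if the ratio of two distinct conjugates of $\alpha$ is a root of unity.

\begin{lemma}\label{nondeg}
A counterexample of least degree to the inequality of Theorem~\ref{main}, or to that of Theorem~\ref{recip}, is non-degenerate.
\end{lemma}

\begin{proof}
Call two conjugates equivalent if their ratio is a root of unity. The Galois group permutes the classes transitively, so they have a common size $j$. The product $\gamma$ of one class is an algebraic integer of degree at most $n/j$, and $\hs{\gamma}=\hs{\alpha}^{\,j}>1$. It is reciprocal if $\alpha$ is. So $\gamma$ is again a counterexample, and $j=1$.
\end{proof}

A \emph{hedgehog} is a finite union of segments $[0,z_j]\subset\C$, its \emph{spikes}. Dubinin~\cite{dubinin} bounded the transfinite diameter of a hedgehog with spikes of equal length by cutting the extremal Green function into pieces and rotating them. We follow his idea, with a circle as one of the cuts.

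\begin{propo}\label{hedgehog}
Let $1<b<a\leq2b$ with $ab\geq3$, and let $N\geq1$ and $0\leq\nu\leq N$ be integers. Let $\cK$ be a hedgehog with $\nu$ spikes of length $a^{1/N}$, $\nu$ spikes of length $b^{1/N}$ and $4(N-\nu)$ spikes of length $1$, in arbitrary directions. Then $d(\cK)^N\leq(a+b)/4$.
\end{propo}

\begin{proof}
\emph{The model.} Write $\zeta=e^{x+iy}$. The Green function $u$ of the complement of $[-b,a]$ is given by $(a+b)\cosh u=|\zeta-a|+|\zeta+b|$. The function $V(x):=\max_y u$ is convex. From
$$
b|\zeta-a|^2+a|\zeta+b|^2=(a+b)(|\zeta|^2+ab)
$$
and the Cauchy-Schwarz inequality we get $\sinh u\leq|\zeta|/\sqrt{ab}$. Equality holds on the circle $\mathcal C=\{b|\zeta-a|=a|\zeta+b|\}$, which has diameter $[-\varrho,0]$, where $\varrho=2ab/(a-b)>2$. Outside $\mathcal C$ and for fixed $x$, the function $u$ is decreasing in $\cos y$. Hence
$$
V(x)=\operatorname{arsinh}(e^x/\sqrt{ab})\quad(e^x\leq\varrho),\qquad V(x)=u(-e^x)\quad(e^x\geq\varrho),
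$$
and $V$ is of class $C^1$. In the second range $V'=e^x((e^x+a)(e^x-b))^{-1/2}$, so that $0\leq1-V'\leq\frac12(a-b)e^{-x}$. Put
$$
A:=\int_\R\big((1-V')^2-\mathbf 1_{x<0}\big)\,dx.
$$
If the first formula for $V$ held everywhere, this integral would be $\log(\sqrt{ab}/4)$. Therefore
\begin{equation}\label{Abound}
A\leq\log\frac{\sqrt{ab}}4+\frac{(a-b)^2}{8\varrho^2}\leq\log\frac{\sqrt{ab}}4+\frac1{128}.
\end{equation}

\emph{Dirichlet's principle.} For a function $W(x,y)\geq0$ put
$$
I(W):=\frac1{2\pi}\iint\big(|\nabla W|^2+2V''W\big)\,dx\,dy.
$$
The integrand is non-negative, so $I(\max_jW_j)\leq\sum_jI(W_j)$.

View $\cK$ on the cylinder $\R\times(\R/2\pi N\Z)$ through $z=e^{(x+iy)/N}$. Let $W\geq0$ be a continuous function on this cylinder with finite Dirichlet integral, such that $W$ and $\nabla W$ are $O(e^{-|x|})$ at both ends. We claim that
\begin{equation}\label{dirichlet}
W\geq V\text{ on }\cK\quad\Longrightarrow\quad N\log d(\cK)\leq A+I(W)/N,
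\end{equation}
with equality when $V-W=g$, where $g$ is $N$ times the Green function of the complement of $\cK$. Indeed, let
$$
J(v):=\frac1{2\pi N}\iint\big(|\nabla v-(1,0)|^2-\mathbf 1_{x<0}\big)\,dx\,dy.
$$
Integration by parts gives $J(V-W)=A+I(W)/N$. Since $g=x-N\log d(\cK)+o(1)$ at $+\infty$, Green's formula gives $J(g)=N\log d(\cK)$. For $v=V-W$ it also gives
$$
2\pi N\,(J(v)-J(g))=\iint|\nabla(v-g)|^2-2\int v\,\Delta g\geq0,
$$
because the positive measure $\Delta g$ is carried by $\cK$, where $g=0$ and $v\leq0$. This proves the claim.

\emph{The pieces.} In the $\zeta$-plane, $V-u$ vanishes on $\mathcal C$ and on $(-\infty,-\varrho]$. Write $V-u=W_a+W_b$, with $W_b$ supported inside $\mathcal C$ and $W_a$ outside. Then $W_a=V$ on $(0,a]$ and $W_b=V$ on $[-b,0)$. The equality case of~\eqref{dirichlet} with $N=1$, followed by~\eqref{Abound}, gives
\begin{equation}\label{pair}
I(W_a)+I(W_b)=\log\frac{a+b}4-A\geq\log2-\frac1{128}>\frac23.
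\end{equation}

For the spikes of length $1$, put $W_1=(|\zeta|-2\re\sqrt{\zeta-1})/\sqrt{ab}$ on the disk $D=\{|\zeta-1|\leq1\}$, with the principal square root, and $W_1=0$ elsewhere. The identity
$$
|\zeta|^2-(2\re\sqrt{\zeta-1})^2=(|\zeta-1|-1)^2
$$
shows that $W_1$ is continuous and non-negative. Clearly $W_1\geq V$ on $(0,1]$. On $D$ we have $V''\leq e^x/\sqrt{ab}$, and an integration by parts yields
\begin{equation}\label{toral}
I(W_1)\leq\frac1{2\pi ab}\int_D\Big(\frac1{|\zeta-1|}-1\Big)\,d\,\mathrm{area}(\zeta)=\frac1{2ab}\leq\frac16.
\end{equation}

Each of $W_a,W_b,W_1$ vanishes on a ray from $0$ to $\infty$. So it may be regarded as a function supported in one horizontal strip of width $2\pi$, and transplanted to our cylinder. Place a vertical translate of the appropriate piece on each spike of $\cK$, and let $W$ be the maximum of these translates. By~\eqref{pair} and~\eqref{toral},
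$$
I(W)\leq\nu\big(I(W_a)+I(W_b)\big)+4(N-\nu)I(W_1)\leq N\Big(\log\frac{a+b}4-A\Big).
$$
Now apply~\eqref{dirichlet}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{recip}]
Take a counterexample $\alpha$ of least degree $n=2N$. Put $b=\max(\hs{\alpha}^{\,n},3/2)$ and $a=b^2$. Then $a+b<4$, and $a,b$ satisfy the hypotheses of Proposition~\ref{hedgehog}.

Let $\nu$ conjugates lie outside the unit circle. Each of them shares its ray with a conjugate inside the circle, and the remaining $2(N-\nu)$ conjugates have modulus $1$. So all the points $\alpha_i^2,\alpha_i^4$ lie on a hedgehog $\cK$ as in the proposition, and $d(\cK)<1$. By (A) and (B), the polynomial $\prod_i(X-\alpha_i^2)(X-\alpha_i^4)$ is a square. But if $|\alpha_1|=\hs{\alpha}>1$, then $\alpha_1^4$ is a simple root of this polynomial, by Lemma~\ref{nondeg}.
\end{proof}

\section{The arithmetic input in the non-reciprocal case: three resultants}\label{s:arith}

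From here to the end of Section~\ref{s:end}, let $\alpha$ be a counterexample of least degree to Theorem~\ref{main}, with minimal polynomial $P=\prod_{i=1}^n(X-\alpha_i)$. It is non-degenerate by Lemma~\ref{nondeg} and non-reciprocal by Theorem~\ref{recip}, and $n\geq29$ by (D). In particular no $\alpha_i$ lies on the unit circle. As $|P(0)|<e^c<2$, we have $P(0)=\pm1$. Thus
$$
F(z):=\frac{P(z)}{P(0)P^\star(z)}=\prod_i\frac{1-z/\alpha_i}{1-\alpha_iz}=1-\lambda qz^k+O(z^{k+1})
$$
for some integers $k,q\geq1$ and a sign $\lambda=\pm1$. Put $K:=n/k$.

\begin{lemma}\label{inner}
At least $k$ conjugates of $\alpha$ lie inside the unit circle, and $K>3$.
\end{lemma}

\begin{proof}
Since $|F|=1$ on the unit circle, $F=B_1/B_2$ with finite Blaschke products $B_1,B_2$, where $\deg B_1$ is the number of inner conjugates. By Rouch\'e's theorem, $B_1-tB_2$ has $\deg B_1$ zeros in the unit disk for $0<t<1$. The function $B_1-B_2$ has a zero of order $k$ at the origin, so $k\leq\deg B_1$ by Hurwitz's theorem. Now (C) gives $\theta<e^{c(n-k)/n}$, that is, $K>3$.
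\end{proof}

We fix the notation
\begin{gather*}
\tau=c/n,\quad\rho=e^\tau,\quad s=e^{-c},\quad R=\rho^k=e^{c/K},\quad r=1/R,\\
w_i=\alpha_i/\rho,\quad S_j=\sum_iw_i^j,\quad\sigma_j=\lambda^jS_{jk}/k,\quad y=-\sigma_1.
\end{gather*}
The $w_i$ lie in the open unit disk, and the $S_j$ are real. The function
$$
f(z):=s\prod_i\frac{1-z/w_i}{1-w_iz}=\sum_{j\geq0}f_jz^j
$$
is a Blaschke product with zeros $w_i$ and real coefficients. With $\mu_k$ the group of $k$-th roots of unity, put
$$
\Gamma:=-\frac1{k^2}\sum_{\zeta\in\mu_k\setminus\{1\}}\ \sum_i\log|f(\zeta w_i)|.
$$
This is finite by non-degeneracy. It measures the clustering of the points $w_i^k$.

Let $a>0$ and $0<\varepsilon<2c$ be parameters, to be chosen in Section~\ref{s:end}. Put
\begin{equation}\label{params}
\eta:=2c\Big(\frac{2c}\varepsilon\Big)^{\frac1{ak}}>2c,\qquad Z:=\varepsilon+a\eta,\qquad\cE:=\frac1k\sum_{0<j<k}e^{-j\eta/n}\frac{S_j^2}j.
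\end{equation}

\begin{propo}\label{energy}
We have
$$
\sum_{j\geq1}e^{-j\varepsilon/K}\frac{\sigma_j^2}j+ae^{-\eta/K}y^2+a\cE+\Gamma+\frac2K\Big(a+\frac1k\Big)\leq K\Big((1+a)c+\frac Z2-\frac{\log k}k\Big).
$$
\end{propo}

\begin{proof}
For $u>0$ and $|w|\leq1$ let
$$
\ell_u(w):=\log|e^{u/2}-e^{-u/2}w|=\frac u2-\sum_{m\geq1}e^{-mu}\frac{\re w^m}m.
$$
Then $\log|1-w|\leq\ell_u(w)$ and $\sum_{\zeta\in\mu_k}\ell_u(\zeta w)=\ell_{ku}(w^k)$. Write $w_{ij}=w_i\bar w_j$.

\emph{The first resultant.} We have
$$
\prod_{\zeta\neq1}\prod_{i,j}|\alpha_j-\zeta\alpha_i|=k^n\prod_{i\neq j}\Big|\frac{\alpha_j^k-\alpha_i^k}{\alpha_j-\alpha_i}\Big|\geq k^n,
$$
because the last product is a rational integer, non-zero by non-degeneracy. Also
$$
\prod_j|\alpha_j-\zeta\alpha_i|=e^c\,|f(\zeta w_i)|\prod_j|1-\zeta w_{ij}|.
$$
Hence
\begin{equation}\label{res1}
n\log k+k^2\Gamma\leq(k-1)nc+\sum_{i,j}\big(\ell_{\varepsilon/K}(w_{ij}^k)-\ell_{\varepsilon/n}(w_{ij})\big).
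\end{equation}

\emph{The second resultant.} As $\alpha$ is non-reciprocal, $\prod_{i,j}|1-\rho^2w_{ij}|=|\mathrm{Res}(P,P^\star)|\geq1$. Each factor is at most $|\rho^2-w_{ij}|=\exp(\tau+\ell_{2\tau}(w_{ij}))$. For an inner conjugate, of modulus $e^{-v_i}$, the diagonal factor is smaller:
$$
\frac{|1-\rho^2w_{ii}|}{|\rho^2-w_{ii}|}=\frac{\sinh v_i}{\sinh(v_i+2\tau)}\leq\frac{v_i}{v_i+2\tau}.
$$
Choose $k$ inner conjugates. Since $\sum_{i=1}^n\log(1/|w_i|)=n\tau$, their $v_i$ have mean at most $(K-1)\tau$. The function $\log(v/(v+2\tau))$ is increasing and concave, so the product of these $k$ ratios is at most $\big(\frac{K-1}{K+1}\big)^k\leq e^{-2k/K}$. Thus
\begin{equation}\label{res2}
2k/K\leq nc+\sum_{i,j}\ell_{2\tau}(w_{ij}).
\end{equation}

\emph{Combining them.} For $|w|=1$, the function $e^{2\ell_u(w)}=2\cosh u-2\re w$ is a power series in $u$ with non-negative coefficients. So $\ell_u(w)$ is convex in $\log u$. Since $\varepsilon\eta^{ak}=(2c)^{1+ak}$, we get
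$$
(1+ak)\,\ell_{2\tau}(w)\leq\ell_{\varepsilon/n}(w)+ak\,\ell_{\eta/n}(w)
$$
on the unit circle, and then in the disk by the maximum principle. Adding $1+ak$ times~\eqref{res2} to~\eqref{res1} therefore gives
\begin{multline*}
n\log k+k^2\Gamma+\frac{2k(1+ak)}K\\
\leq nk\Big((1+a)c+\frac Z2\Big)-\sum_{m\geq1}e^{-m\varepsilon/K}\frac{S_{mk}^2}m-ak\sum_{m\geq1}e^{-m\eta/n}\frac{S_m^2}m.
\end{multline*}
Discard the terms $m>k$ of the last sum, and divide by $k^2$.
\end{proof}

The third resultant is taken against a fixed product of cyclotomic polynomials, as in the method of auxiliary functions (cf.~\cite{survey,rhinwu}). Put
$$
\chi_j:=2(-1)^j+2\cos\frac{2\pi j}3,\qquad T(L):=\frac14\sum_{j\geq2}\frac{\chi_j^2}je^{-j/L}.
$$
The sequence $(\chi_j)_{j\geq1}$ has period six and begins $-3,1,0,1,-3,4$.

\begin{lemma}\label{cyclo}
We have
$$
\sum_{j\geq2}e^{-j\varepsilon/K}\frac{\sigma_j^2}j\geq2.4\,ry-3.2\,c-0.64\,T\Big(\frac K{2c-\varepsilon}\Big).
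$$
\end{lemma}

\begin{proof}
Let $Q(X)=(1+X)^2(1+X+X^2)$. Then $\prod_i|Q(\lambda\alpha_i^k)|\geq1$. Apply the inequality $|1-Rz|\leq R|1-rz|$, valid for $|z|\leq1$, to each linear factor, and expand the logarithms. This gives $\sum_{j\geq1}\chi_jr^j\sigma_j/j\leq4c$, that is,
$$
3ry-4c\leq-\sum_{j\geq2}\chi_jr^j\sigma_j/j.
$$
Multiply by $0.8$ and use $-0.8\chi_jr^j\sigma_j\leq e^{-j\varepsilon/K}\sigma_j^2+0.16\chi_j^2r^{2j}e^{j\varepsilon/K}$.
\end{proof}

\section{The analytic input: Schur's inequality and the clustering of conjugates}\label{s:anal}

We now bound $\Gamma$ and $y$ from below in terms of one quantity $\delta$. It is small when $f$ has $k$ zeros near the solutions of $\lambda z^k=b$, where from now on
$$
b:=5/8,\qquad d:=1-b^2=39/64,\qquad x:=\lambda z^k.
$$

We work in the Hardy space $H^2$ of the unit disk. For a finite Blaschke product $g$, let $\cM_g=H^2\ominus gH^2$, and let $\mathsf T_g^*$ be the adjoint of multiplication by $g$. Then $\|\mathsf T_g^*v\|=\dist(v,\cM_g)$. The functions
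$$
v_i=\frac{\sqrt d\,z^i}{1-bx},\qquad0\leq i<k,
$$
are orthonormal. Define
$$
\delta:=\frac1k\sum_{0\leq i<k}\dist(v_i,\cM_f)^2.
$$

\begin{lemma}\label{cluster}
For every $M>0$ we have $\Gamma\geq\frac12(1-\frac1k)(1+\log M)-M\delta$.
\end{lemma}

\begin{proof}
Choose a $k$-dimensional subspace $\mathcal L\subset\cM_f$ containing the orthogonal projections of all the $v_i$ to $\cM_f$. For $\zeta\in\mu_k$, let $\Pi_\zeta$ be the orthogonal projection onto the image of $\mathcal L$ under the rotation $v(z)\mapsto v(\zeta z)$. This image lies in $\cM_g$, where $g(z)=f(\zeta z)$. Put $\Delta_\zeta=1-\frac1k\tr(\Pi_1\Pi_\zeta)$.

The functions $1/(1-\bar w_iz)$ form a basis of $\cM_f$. They are eigenvectors of the contraction $\mathsf T_g^*$, with eigenvalues $\overline{f(\zeta w_i)}$. Extend an orthonormal basis $u_1,\ldots,u_k$ of $\mathcal L$ to one of $\cM_f$. Hadamard's determinant inequality and the inequality of the means give
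$$
\prod_{i=1}^n|f(\zeta w_i)|^2\leq\prod_{j=1}^k\dist(u_j,\cM_g)^2\leq\Delta_\zeta^k.
$$

Let $\Pi=\frac1k\sum_\zeta\Pi_\zeta$, and let $\Pi_0$ be the projection onto the span of the $v_i$. That span is invariant under the rotations, so $\tr(\Pi\Pi_0)=\tr(\Pi_1\Pi_0)=k(1-\delta)$. From $\tr\big((\Pi-\Pi_0)^2\big)\geq0$ we get $\tr(\Pi^2)\geq k(1-2\delta)$. Since $\Pi$ commutes with the rotations,
$$
\sum_\zeta\Delta_\zeta=k-\tr(\Pi_1\Pi)=k-\tr(\Pi^2)\leq2k\delta.
$$
Therefore
$$
\Gamma\geq-\frac1{2k}\sum_{\zeta\neq1}\log\Delta_\zeta\geq\frac1{2k}\sum_{\zeta\neq1}(1+\log M-M\Delta_\zeta),
$$
and the lemma follows.
\end{proof}

The next lemma is a form of Schur's inequality $|f_k|\leq1-s^2$ with a remainder term. For $0<j<k$ put
$$
\omega_j=\sqrt{\frac{k-j}j},\qquad m_j=\frac12\max(\omega_j-1,0)^2.
$$
Both sequences are non-increasing, $m_j=0$ for $j\geq k/2$, and
\begin{equation}\label{weights}
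\omega_j\omega_{k-j}=1,\qquad\omega_j+m_j\leq\frac{1+\omega_j^2}2=\frac k{2j}.
\end{equation}

\begin{lemma}\label{schur}
We have
$$
\frac{\lambda f_k}s+\frac1{2s}\sum_{0<j<k}m_jf_j^2\geq0.2237\,\delta-0.8708.
$$
\end{lemma}

\begin{proof}
For any power series $g$, write $g(z)=\sum_{0\leq j<k}z^jg^{(j)}(x)$. The backward shift $B=\mathsf T_z^*$ satisfies $Bv_i=v_{i-1}$ for $i>0$, and $Bv_0=\lambda bv_{k-1}$. So $\lambda B^k=b$ on the span of the $v_i$, and there $\mathsf T_f^*=\sum_jf^{(j)}(b)B^j$. It follows that
\begin{equation}\label{delta}
\delta=\sum_{0\leq j<k}\Big(1-\frac{dj}k\Big)f^{(j)}(b)^2.
\end{equation}

Let $g=(1-bx)f-(b-x)$. Since $|f|=1$ on the unit circle,
$$
\|g\|^2=2(1+b^2-2bs+\lambda f_k).
$$
The first coefficients of $g$ are $g_0=s-b$ and $g_j=f_j$ for $0<j<k$, and $g^{(j)}(b)=d\,f^{(j)}(b)$ for all $j$. Put $m_0=2/3$. The Cauchy-Schwarz inequality gives
$$
g^{(j)}(b)^2\leq\Big(\frac1{1+m_j}+\frac{b^2}d\Big)\big(\|g^{(j)}\|^2+m_jg_j^2\big),
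$$
which is to say
\begin{equation}\label{cs}
d^3f^{(j)}(b)^2\leq\Big(1-\frac{dm_j}{1+m_j}\Big)\big(\|g^{(j)}\|^2+m_jg_j^2\big).
\end{equation}

We claim that $\frac jk+\frac{m_j}{1+m_j}\geq\frac25$. This is clear for $j=0$ and for $j\geq k/2$. Otherwise put $v=\omega_j-1>0$. The claim becomes
$$
2-8v+7v^2+6v^3+3v^4\geq0.
$$
This is obvious for $v\leq1/4$. For $v\geq1/4$, write the left side as $2(1-2v)^2+v^2(6v-1)+3v^4$.

By the claim and the inequality of the means, $(1-\frac{dj}k)(1-\frac{dm_j}{1+m_j})\leq(1-\frac d5)^2$. So~\eqref{delta} and~\eqref{cs} yield
$$
\frac{d^3\,\delta}{(1-d/5)^2}\leq2(1+b^2-2bs+\lambda f_k)+\frac23(s-b)^2+\sum_{0<j<k}m_jf_j^2.
$$
Divide by $2s$, where $s=0.6558656\ldots$, and note that
\[
\frac{d^3}{2s(1-d/5)^2}=0.22371\ldots,\qquad\frac{1-s^2+\frac43(s-b)^2}s=0.87077\ldots.\qedhere
\]
\end{proof}

It remains to pass from the coefficient $f_k$ to the power sum $y$. Put
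$$
U:=\frac K{2c}-\frac12,\qquad Y:=\frac12-\frac c{4K}+0.1292\,U.
$$

\begin{propo}\label{trace}
We have $y\geq Y+0.2237\,U\delta-0.58\sinh(c/K)\,e^{\eta/(2K)}\,\cE$.
\end{propo}

\begin{proof}
Factor $f(z)=sF(\rho z)E(z)$, where
$$
E(z)=\prod_i\frac{1-\rho^2w_iz}{1-w_iz}=e^{-\varphi(z)},\qquad\varphi(z)=\sum_{j\geq1}(\rho^{2j}-1)\frac{S_j}jz^j.
$$
Subscripts will denote Taylor coefficients. We have $f_j=sE_j$ for $j<k$, and $\lambda f_k/s=\lambda E_k-qR$ with $q\geq1$. Also $-\lambda\varphi_k=(R^2-1)y$. So Lemma~\ref{schur} gives
\begin{equation}\label{pretrace}
(R^2-1)y\geq R-0.8708+0.2237\,\delta-\mathcal N,\qquad\mathcal N:=|E_k+\varphi_k|+\frac s2\sum_{0<j<k}m_jE_j^2.
\end{equation}

To estimate $\mathcal N$, put $\varrho=\rho^{-1}e^{-\eta/(2n)}<\rho^{-2}$ and $\psi(z)=\varphi(\varrho z)$. The function $\psi$ is holomorphic in the unit disk. It satisfies $\re\psi\geq-c$ there, because $|1-\rho v|\leq\rho|1-v/\rho|$ for $|v|\leq1$. On the half-plane $\re v\geq-c$, the functions
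$$
G_1(v)=\frac{1-e^{-v}}v=\int_0^1e^{-tv}\,dt,\qquad G_2(v)=\frac{e^{-v}-1+v}{v^2}=\int_0^1(1-t)e^{-tv}\,dt
$$
are bounded in modulus by $G_1(-c)<1.25$ and $G_2(-c)<0.58$ respectively.

If $g$ is holomorphic and bounded in the disk, then $\sum_{j\leq J}|(g\psi)_j|^2\leq\|g\|_\infty^2\sum_{j\leq J}\psi_j^2$ for every $J$, as one sees by truncating $\psi$. By partial summation, the same inequality holds with any non-negative non-increasing weights. In what follows all sums are over $0<j<k$.

First, $\varrho^k(E_k+\varphi_k)=\sum\psi_{k-j}\,(\psi G_2(\psi))_j$. The Cauchy-Schwarz inequality with the weights $\omega_j=1/\omega_{k-j}$ gives
$$
\varrho^k|E_k+\varphi_k|\leq0.58\sum\omega_j\psi_j^2.
$$
Second, $\varrho^jE_j=-(\psi G_1(\psi))_j$, and $\varrho^k\leq\varrho^{2j}$ whenever $m_j\neq0$. Hence
$$
\varrho^k\,\frac s2\sum m_jE_j^2\leq\frac{1.25^2s}2\sum m_j\psi_j^2\leq0.58\sum m_j\psi_j^2.
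$$
Finally, for $j<k$,
$$
|\psi_j|=\frac{2\sinh(j\tau)}je^{-j\eta/(2n)}|S_j|\leq\frac{2\sinh(c/K)}ke^{-j\eta/(2n)}|S_j|.
$$
Together with~\eqref{weights}, these estimates give
$$
\mathcal N\leq0.58\cdot2\varrho^{-k}\sinh^2(c/K)\,\cE=0.58\,(R^2-1)\sinh(c/K)\,e^{\eta/(2K)}\cE.
$$
Insert this in~\eqref{pretrace}, divide by $R^2-1$, and use $\frac1{R+1}\geq\frac12-\frac c{4K}$ and $\frac1{R^2-1}\geq U$.
\end{proof}

\section{Putting the inputs together: proof of Theorem~\ref{main}}\label{s:end}

We first show that $T$ lies below its tangents.

\begin{lemma}\label{concave}
The function $T(L)$ is concave for $L\geq7/2$.
\end{lemma}

\begin{proof}
With $u=1/L$ we have
$$
T'(L)=\frac{u^2H(u)}{8\sinh3u},\qquad H(u)=2\cosh u+9e^{-2u}+16e^{-3u}+9e^{-4u}.
$$
The logarithmic derivative of this expression in $u$ is at least $1/u-3u+H'/H$. The function $H'/H$ is increasing, as $H$ is a positive combination of exponentials. It equals $-17/6$ at $u=0$ and exceeds $-2.53$ at $u=1/4$. On the other hand $1/u-3u\geq3.25$ for $u\leq1/4$, and $1/u-3u>2.64$ for $u\leq2/7$. So $T'$ increases with $u$ on $(0,2/7]$.
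\end{proof}

Summing the series gives, with $t=e^{-1/L}$,
$$
4T(L)=-6\log(1-t)-\log(1+t+t^2)-4\log(1-t+t^2)-9t.
$$
The tangents at $L=4.5,\ 6.5,\ 10,\ 20,\ 100$ now show that $T(L)\leq T_0+T_1L$ for all $L\geq7/2$, for each of the five pairs $(T_0,T_1)$ in the following table.

\begin{center}
\small
\begin{tabular}{ccc|ccc|rc|cc|cc}
&&&&&&&&\multicolumn{2}{c|}{$\Phi(K_1,h)>$}&\multicolumn{2}{c}{$\Phi(K_2,h)>$}\\
$K_1$&$K_2$&$k_0$&$\Lambda$&$a$&$\gamma$&$T_0$&$T_1$&$h=0$&$h=\frac1{k_0}$&$h=0$&$h=\frac1{k_0}$\\[2pt]\hline
3&4&8&4.5&0.465&1.1&$-0.195$&0.170&0.08&0.04&0.05&0.05\\
4&5.5&6&5.2&0.39&1.2&$-0.063$&0.146&0.27&0.06&0.43&0.26\\
5.5&7&5&6&0.35&1.4&0.214&0.112&0.57&0.16&0.94&0.57\\
7&9.5&4&6.5&0.35&1.4&0.878&0.065&0.79&0.24&1.6&1.0\\
9.5&14&3&7.5&0.35&1.4&0.878&0.065&1.7&0.52&3.7&2.3\\
14&28&2&9.5&0.35&1.4&2.97&0.015&3.6&0.67&14&9.8\\
28&$\infty$&1&18&0.7&0.7&2.97&0.015&19&2.1&--&--
\end{tabular}
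\end{center}

\noindent The function $\Phi$ in the last four columns is defined in~\eqref{Phi} below.

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{The parameters.} By Lemma~\ref{inner} there is a row with $K_1\leq K\leq K_2$. Since $n\geq29$, we have $k\geq29/K_2$, and so $h:=1/k$ lies in $(0,1/k_0]$. Take $\Lambda,a,\gamma$ from this row and put $\varepsilon=\gamma h<2c$. By~\eqref{params},
$$
\eta=2c\exp\Big(\frac ha\log\frac{2c}{\gamma h}\Big),\qquad Z=\gamma h+a\eta.
$$
We regard these as functions of a real variable $h\in[0,1/k_0]$, continuous at $0$.

The function $\eta$ increases up to its maximum at $h=2c/(e\gamma)$. In the first two rows it is thus largest at $h=1/k_0$, where it is less than $1.38$ and $1.57$ respectively. In the other rows $a\gamma=0.49$, and $\eta\leq2c\exp(2c/(0.49e))<1.6$. Evaluating at $K=K_1$, one checks that
\begin{gather}
0.58\,\Lambda\sinh(c/K)\,e^{\eta/(2K)}\leq a,\label{cond1}\\
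\eta\leq1.6,\qquad w:=1+a-Z/K\geq1.17,\qquad0<\Lambda-2.4r\leq0.81K\label{cond2}
\end{gather}
on the whole rectangle $[K_1,K_2]\times[0,1/k_0]$.

\emph{The inequality.} In Proposition~\ref{energy} the total coefficient of $y^2$ is $e^{-\varepsilon/K}+ae^{-\eta/K}\geq w$. Lemma~\ref{cyclo} contributes a term $2.4ry$, and
$$
wy^2+2.4ry\geq\Lambda y-\frac{(\Lambda-2.4r)^2}{4w}.
$$
Bound $\Lambda y$ by Proposition~\ref{trace}, and $\Gamma$ by Lemma~\ref{cluster} with $M=0.2237\Lambda U$. The terms in $\delta$ cancel. The terms in $\cE$ have a non-negative sum, by~\eqref{cond1}. Finally, $K/(2c-\varepsilon)>7/2$, and $1/K\geq(2K_*-K)/K_*^2$ with $K_*:=K_1+\frac12$. We conclude that $\Phi(K,h)\leq0$, where
\begin{equation}\label{Phi}
\begin{split}
\Phi(K,h):={}&\Lambda Y-\frac{(\Lambda-2.4e^{-c/K})^2}{4(1+a-Z/K)}-3.2c-0.64\Big(T_0+\frac{T_1K}{2c-\gamma h}\Big)\\
&+\frac{1-h}2\big(1+\log(0.2237\Lambda U)\big)+2(a+h)\frac{2K_*-K}{K_*^2}\\
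&-K\Big((1+a)c+\frac Z2+h\log h\Big).
\end{split}
\end{equation}
We obtain a contradiction by showing that $\Phi>0$ on the rectangle.

\emph{Concavity in $K$.} The functions $Y$, $\log U$, $e^{-c/K}$ and $w$ are concave for $K\geq3$. For $v,w>0$ the function $v^2/w$ is jointly convex, increasing in $v$ and decreasing in $w$. So the second term of~\eqref{Phi}, with its sign, is concave. The remaining terms are affine in $K$.

\emph{Concavity in $h$.} The function $Z$ enters through $-\Psi(Z)$, where
$$
\Psi(Z)=\frac{KZ}2+\frac{(\Lambda-2.4r)^2}{4(1+a-Z/K)}.
$$
This is convex, and~\eqref{cond2} gives $0<\Psi'\leq K\big(\frac12+(0.81/2.34)^2\big)<0.62K$. Differentiating $\eta$ twice shows that $Z''(h)\geq-\eta/h\geq-1.6/h$. Hence
$$
\frac{\partial^2}{\partial h^2}\big(-\Psi(Z)-Kh\log h\big)\leq(0.62\cdot1.6-1)\frac Kh<0.
$$
The other terms are affine or concave in $h$.

\emph{The corners.} It is therefore enough to evaluate $\Phi$ at the corners of each rectangle. Direct substitution in~\eqref{Phi} gives the lower bounds in the table, all of which are positive. The smallest value occurs at $(K,h)=(3,1/8)$. There $\eta=1.3737\ldots$, and the seven terms of~\eqref{Phi} are, to four decimals,
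$$
3.8687-1.2086-1.3498-0.3375+0.9292+0.3853-2.2385>0.048.
$$
In the last row, $\Phi(K,h)/K$ tends to a limit greater than $1$ as $K\to\infty$, both for $h=0$ and for $h=1$. So by concavity the two corners at $K=28$ suffice.

Thus $\Phi>0$ in every case, and no counterexample exists.
\end{proof}

\section{Earlier bounds and some questions}\label{s:further}

\subsection{} We compare the known lower bounds for $n\log\hs{\alpha}$. For arbitrary $\alpha$, the best previous constant known to us is Dimitrov's $\frac14\log2=0.1732\ldots$~\cite{dimitrov}. For non-reciprocal $\alpha$, Smyth's theorem (C) gives $\log\theta=0.2811\ldots$, and Dubickas~\cite{dubickas} raised this to $0.3096$ in large degree. Theorem~\ref{main} replaces both by the optimal constant $0.4217\ldots$.

For reciprocal $\alpha$ \emph{with no conjugate on the unit circle}, Dimitrov obtained $\frac12\log2=0.3465\ldots$. Pritsker~\cite{pritsker} improved this to $\frac12\log(1+\sqrt2)=0.4406\ldots$, which established Boyd's constant for that class. Theorem~\ref{recip} removes the hypothesis on the conjugates and gives $0.4456\ldots$.

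\subsection{Open problems} Boyd~\cite{boyd} also conjectured that the least house in each degree is attained only by non-reciprocal numbers. Theorems~\ref{main} and~\ref{recip} prove this when $3\mid n$. For the other degrees we determine neither the least house nor the nature of the numbers attaining it. In view of $X^n-2$, non-reciprocity would follow in all degrees from Theorem~\ref{recip} with a constant larger than $2$. The computations of Stankov~\cite{stankov} suggest that the best constant in that theorem is $3.268\ldots$.

Both of our proofs use a bound on every conjugate, and they give no new lower bound in Lehmer's problem. It would be interesting to know whether the method of Sections~\ref{s:arith} and~\ref{s:anal} extends to Dimitrov's relative theorem over abelian and totally $p$-adic fields.

\end{document}
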